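# Deformation invariance of Donaldson–Thomas invariants of Artin stacks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Donaldson–Thomas invariants are constant in families of $(-1)$-shifted symplectic Artin stacks with proper good moduli spaces, provided that automorphisms are counted by an orbifold Euler characteristic, which we construct. No orientation, linear structure or global quotient presentation is needed. This gives deformation invariant counts of orthogonal and symplectic complexes on every projective Calabi–Yau threefold. It also extends the deformation invariance theorem of Joyce and Song to Bridgeland semistable complexes. In contrast, Bu's original numerical orthosymplectic invariants, which omit the orbifold weights, are not deformation invariant. This disproves his conjecture as stated.

## 1 Introduction

**1.1.1.** Donaldson–Thomas (DT) invariants can be defined as Euler characteristics weighted by the Behrend function $\nu$. Their enumerative meaning rests on their being constant in families. This is known in the following situations:

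1. Projective moduli with finite stabilizers, where the invariant is the degree of a virtual class, by Behrend [Be] and Maulik–Treumann [MT].
2. Gieseker semistable sheaves on Calabi–Yau threefolds with $H^1(\mathcal O)=0$, by Joyce–Song [JS].
3. Bridgeland stable complexes, when there are no strictly semistable objects [PT; BLM+, §28].

Kiem–Li–Savvas [KLS] and Savvas [Sav] construct different deformation invariant numbers using Kirwan blow-ups.

**1.1.2.** Bu [Bu1] extended the motivic theory from $\mathrm{GL}(n)$ to $\mathrm O(n)$ and $\mathrm{Sp}(2n)$. He constructed a stack function $\epsilon^{\rm sd}=\delta^{-1/2}\diamond\delta^{\rm sd}$ on the stack of semistable self-dual objects, and defined
$$\mathrm{DT}^{\rm sd}=\int\epsilon^{\rm sd}\,\nu\,d\chi .$$
He conjectured that these numbers are deformation invariant [Bu1, Conjecture 7.4.3(iii)]. The construction was developed further in [Bu2], and extended to general stacks by Bu–Ibáñez Núñez–Kinjo [BIK]. To our knowledge, deformation invariance has remained open in these settings.

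**1.1.3.** Our results are as follows. We consider a class of stack functions $\epsilon$, called *epsilon motives*, which includes those of Joyce and Bu. We define an integral $\int\epsilon\,\varphi\,d\chi^{\rm orb}$ by requiring the Euler characteristic of a stack to equal the orbifold Euler characteristic of its inertia stack. For the classifying stack of a finite group $\Gamma$, it gives $1/|\Gamma|$, whereas $\int d\chi$ gives $1$.

- **Theorem 5.2.1.** *In a family of $(-1)$-shifted symplectic stacks with proper good moduli spaces, $\int\epsilon\,\nu\,d\chi^{\rm orb}$ is constant.*
- **Theorem 5.3.2.** *If the family is oriented, the invariant obtained from the DT Hodge module in place of $\nu$ is also constant.*
- **Theorem 6.1.2.** *On Calabi–Yau threefolds, the generalized DT invariants of Bridgeland semistable complexes are deformation invariant. So are the orbifold counts of orthogonal and symplectic complexes.*
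- **Theorem 6.2.1.** *There is a family of Calabi–Yau threefolds with $H^1(\mathcal O)=0$ in which $\mathrm{DT}^{\rm sd}$ is not constant.*

**1.1.4.** The proof has two main steps. First, integration against an epsilon motive is, locally on the good moduli space, a linear combination of Euler characteristics of Deligne–Mumford stacks (Theorem 3.1.4). These are GIT quotients involving a projective space $\mathbb P(R^{\oplus n})$, and the combination is a derivative at $n=0$. The auxiliary data are inspired by the pairs of [JS] and the flags of Mochizuki [Mo].

Second, the Behrend function does not commute with specialization. We show that the defect is the difference between the two conic limits of a non-conic Lagrangian cycle (Proposition 5.1.2). The first step lets us push this cycle to the good moduli space, where properness makes the defect integrate to zero.

**1.1.5.** We do not prove wall-crossing formulae for the orbifold invariants, or the boundedness statement in [Bu1, Conjecture 7.4.3(i)]. We also do not compare our epsilon motives with those of arbitrary stability measures in [BIK].

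**1.1.6.** Epsilon motives are introduced in §2, and the framing theorem is proved in §3. We treat Lagrangian cycles in §4, deformation invariance in §5, and threefolds in §6. Two combinatorial proofs are placed in the appendices.

**1.1.7. Conventions.** We work over $\mathbb C$. Classical stacks are of finite type with affine diagonal, and reductive groups may be disconnected. Stack functions, constructible functions and cycles have real coefficients.

Write $\mathrm P(\mathcal Y)\in\mathbb Q(\mathbb L^{1/2})$ for the virtual Poincaré polynomial, so that $\mathrm P([Y/\mathrm{GL}_N])=\mathrm P(Y)/\mathrm P(\mathrm{GL}_N)$. For a stack function $e$ and a constructible function $\varphi$, the integral $\int e\,\varphi\,d\chi$ is the value of $\mathrm P(e\,\varphi)$ at $\mathbb L^{1/2}=1$, when this is finite.

For a Deligne–Mumford stack $F$, this is the weighted Euler characteristic $\chi(F,\varphi)$ of its coarse space. We put $\chi^{\rm orb}(F,\varphi)=\chi(F,\varphi/|\mathrm{Aut}|)$. Integrals $d\chi_c$ over semialgebraic sets use the compactly supported Euler characteristic.

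## 2 Epsilon motives

### 2.1 Primitive functionals

**2.1.1.** Let $\mathfrak t$ be the real span of a lattice, with a Euclidean norm and unit sphere $S$. Fix a finite arrangement of rational hyperplanes with intersection $\{0\}$. Its *faces* are relatively open cones, and its *flats* are their spans. Let $\mathfrak F$ be the space of functions on $\mathfrak t$ that are constant on faces.

A functional $a\colon\mathfrak F\to\mathbb R$ is *primitive* if the following holds for every one-dimensional flat $\ell$: we have $a(f)=0$ whenever $f$ is constant on the faces of the subarrangement of hyperplanes containing $\ell$.

For $f\in\mathfrak F$ and $\theta\in\mathfrak t^*$, define
$$f^\vee(\theta)=f(0)-\int_{S\cap\{\theta\ge\eta\}}f\,d\chi_c,\qquad 0<\eta\ll1 .$$
If $C$ is a closed convex cone, then $1_C^\vee(\theta)$ is $1$ when $\theta\le0$ on $C$, and $0$ otherwise. Call $\theta$ *generic* if it vanishes on no one-dimensional flat.

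**2.1.2. Lemma.** *A functional is primitive if and only if it has the form $a(f)=\sum_\theta m_\theta f^\vee(\theta)$, a finite sum over generic $\theta$.*

The proof is in Appendix A. In the language of [AM], the lemma says that Dynkin elements span the Zie elements. Compare [LNO] for the braid arrangement.

The $\theta$ may be perturbed without changing $a$. Hence a primitive functional extends to any finer arrangement, restricts to a primitive functional on any flat, and kills every $f\in\mathfrak F$ that is invariant under translation along a line.

**2.1.3. Examples.** The following functionals are primitive.

(i) On the type B arrangement in $\mathbb R^r$, put $a(1_\sigma)=\binom{-1/2}{\dim\sigma}$. A face of dimension $n$ has $\binom xn$ lattice points in $[-x,x]^r$, so $a$ evaluates this counting polynomial at $x=-1/2$. The hyperplanes containing a one-dimensional flat form an arrangement of type $A_{k-1}\times B_{r-k}$. Each of its faces has $\binom{2x+1}{j}\binom xi$ lattice points in the cube, with $j\ge1$. This vanishes at $x=-1/2$.

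(ii) On the braid arrangement in $\mathbb R^r/\mathbb R$, put $a(1_\sigma)=(-1)^{n-1}/n$ for a face with $n$ blocks. This is the linear coefficient of the number $\binom xn$ of points of $\{1,\dots,x\}^r$ lying over $\sigma$. The relevant subarrangements give products $\binom xj\binom x{j'}$ with $j,j'\ge1$, which have no linear term.

(iii) On any arrangement, let $a(f)$ be the average of $f^\vee$ for the standard Gaussian measure on $\mathfrak t^*$.

### 2.2 Charts

**2.2.1.** Let a reductive group $G$ act on an affine scheme $Z$, embedded as a closed subscheme of a representation $V$. Let $T$ be a maximal torus, $W=N(T)/T$, and $\mathfrak t$ the space of real cocharacters, with a $W$-invariant norm.

For $\lambda\in\mathfrak t$, let $Z^{\lambda\ge0}$ be the intersection of $Z$ with the sum of the weight spaces on which $\lambda\ge0$. Let $P_\lambda=G^{\lambda\ge0}$ for the conjugation action, and write $\delta_\lambda=[Z^{\lambda\ge0}/P_\lambda]$.

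A *chart* is a triple $(Z,G,a)$. Here $a$ is a $W$-invariant primitive functional for a $W$-invariant arrangement on whose faces $Z^{\lambda\ge0}$ and $P_\lambda$ are constant. The stabilizer $W_\lambda=(N(T)\cap P_\lambda)/T$ is then constant on faces too. Define a stack function on $[Z/G]$ by
$$\epsilon_a=\sum_{\sigma\in\{\text{faces}\}/W}a(1_\sigma)\,\delta_\sigma
=a\Big(\lambda\mapsto\frac{|W_\lambda|}{|W|}\,\delta_\lambda\Big).$$

**2.2.2. Fixed loci.** Let $g\in G$ be semisimple, with centralizer $G^g$. After conjugation, $T$ contains a maximal torus of $G^g$. Its cocharacter space $\{\lambda: g\in P_\lambda\cap P_{-\lambda}\}$ is a union of faces, hence a flat. Restricting $a$ gives a chart $(Z^g,G^g,a^g)$.

A semisimple element of $P_\lambda$ lies in a Levi subgroup. It follows that $\epsilon_{a^g}$ is obtained from $\epsilon_a$ by the operation $[Y/G]\mapsto[Y^g/G^g]$.

**2.2.3. Definition.** Let $\pi\colon\mathcal X\to M$ be a good moduli space. An *epsilon motive* on $\mathcal X$ is a choice of stack function on each closed fibre of $\pi$, with the following property. The space $M$ has an étale cover by affine schemes $M'$ with $\mathcal X\times_MM'\simeq[Z/G]$, for charts $(Z,G,a)$ such that $\epsilon_a$ restricts to the chosen functions.

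**2.2.4. Examples.** By [AHR, Theorem 4.12], every closed point $x\in\mathcal X$ has such a neighbourhood $[Z/G]$, with $G=\mathrm{Aut}(x)$ fixing $x\in Z$. After shrinking $M'$, we may take $V$ to be the sum of $T_xZ$ and a trivial representation. The maps $Z^\lambda/\!\!/G^\lambda\to M'$ are finite. So we may also assume that any given locally constant invariant of $\lambda$-fixed points agrees with its value at $x$. The stack of filtrations of $[Z/G]$ is the disjoint union of the $\delta_\lambda$, over integral $\lambda$ modulo $W$ [HL, §1.4].

(i) Let $\mathcal X$ parametrize semistable self-dual objects, and let $x=(E,\phi)$. Then $G$ is a product of general linear, orthogonal and symplectic groups, and $T$ acts on $E$ with weights $\pm e_i$ and possibly $0$. All weights of $V$ therefore define hyperplanes of the type B arrangement. A face of dimension $n$ contains exactly one $\lambda$ whose non-zero coordinates have absolute values $1,\dots,n$. These $\lambda$ classify self-dual filtrations with $n$ non-zero isotropic steps. Thus $\epsilon^{\rm sd}$ of [Bu1, §5.1] is an epsilon motive, with $a$ as in 2.1.3(i).

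(ii) Let $\mathcal X$ be the $\mathbb G_m$-rigidification of a stack of semistable objects. The same argument with 2.1.3(ii) shows that Joyce's $\epsilon=\log\delta$ is an epsilon motive on $\mathcal X$.

(iii) Let $\mathcal X$ have a quadratic norm on graded points [HL], as every quotient by $\mathrm{GL}_N$ does. Then 2.1.3(iii) defines an epsilon motive. The charts agree on common fibres because Gaussian measures project to Gaussian measures.

### 2.3 Orbifold integration

We shall see in Theorem 3.1.4 that $\int\epsilon_a\,\varphi\,d\chi$ is always finite. The idea of defining an orbifold Euler characteristic by inverting the inertia operator appears in the linear setting in Behrend–Ronagh [BR].

**2.3.1. Proposition.** *There is a unique way to define numbers $\int\epsilon_a\,\varphi\,d\chi^{\rm orb}$, for all charts and all constructible functions $\varphi$ on $[Z/G]$, such that*
$$\int_{[Z/G]}\epsilon_a\,\varphi\,d\chi=\sum_{[g]}\int_{[Z^g/G^g]}\epsilon_{a^g}\,\varphi\,d\chi^{\rm orb},\tag{1}$$
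*where the sum is over semisimple conjugacy classes and has finitely many non-zero terms.*

*Proof.* Let $K(Z,G)$ be the group of central elements acting trivially on $Z$. Each of its elements contributes the unknown integral to (1).

If this group is infinite, the integral must be zero. In that case (1) holds. Indeed, every $K(Z^g,G^g)$ is infinite, and $\epsilon_a=0$ because $|W_\lambda|\delta_\lambda$ is invariant along a central cocharacter.

If the group is finite, (1) determines the integral by noetherian induction, provided that only finitely many classes have $K(Z^g,G^g)$ finite. To check this, recall that finitely many diagonalizable subgroups of $G$ meet all semisimple classes. Only finitely many pairs $(Z^g,G^g)$ arise from their elements, and $g\in K(Z^g,G^g)$. ∎

## 3 Framings

### 3.1 The framing theorem

**3.1.1.** Let $X$ be a projective $G$-variety with an ample linearized $\mathbb Q$-line bundle, and put $Y=Z\times X$. Let $\mu(x,\lambda)$ be the least $\lambda$-weight occurring in $x\in X$. A point $(z,x)$ is unstable if and only if some translate satisfies $z\in Z^{\lambda\ge0}$ and $\mu(x,\lambda)>0$ for some $\lambda$. For $\lambda\in S$, put
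$$Y_\lambda=Z^{\lambda\ge0}\times\{x:\mu(x,\lambda)\ge\eta\}.$$

**3.1.2. Lemma.** *For sufficiently small $\eta>0$, depending only on the sets of weights involved, there is an identity of stack functions*
$$[Y^{\rm ss}/G]=[Y/G]-\int_{S/W}[Y_\lambda/P_\lambda]\,d\chi_c .$$

This is a GIT form of the Langlands inversion used in [LR]. We prove it in Appendix B.

**3.1.3. Definition.** A *framing* of a chart consists of representations $R_j$ of $G$, real numbers $c_j$, and a polarized $G$-variety $\Phi$, satisfying the following conditions.

- **(F1)** We have $\sum_jc_j\operatorname{ch}_TR_j=\sum_\theta m_\theta e^\theta$, where the $\theta$ are generic and $a(f)=\sum m_\theta f^\vee(\theta)$.
- **(F2)** The variety $\Phi$ is a non-empty disjoint union of products of complete flag varieties of representations. All points of a face order the weights of each of these representations in the same way. For each weight $u$ of the polarization at a $T$-fixed point, $\theta+u$ and $\theta$ have the same sign on every one-dimensional face.
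- **(F3)** For all $j$ and $n$, the semistable points of $V\times\mathbb P(R_j^{\oplus n})\times\Phi$ have finite stabilizers. Here the projective space is polarized by $\mathcal O(1)$.

Framings exist after refining the arrangement. Take $\Phi$ to be the complete flag variety of a faithful representation $R_0$, and add the hyperplanes given by differences of its weights. By Lemma 2.1.2, we can choose $m$ to be $W$-invariant and supported on generic characters. Characters of representations of $G$ span the $W$-invariant elements of the group ring, which gives (F1).

The weights of the polarization are $u=\sum u_i\chi_i$. Here the $\chi_i$ are the weights of $R_0$ in some order, and $(u_i)$ ranges over an open cone. Small $(u_i)$ give (F2).

If (F3) fails, some closed semistable orbit contains a point whose stabilizer in $T$ has positive dimension. The identity component of this stabilizer belongs to a finite list of tori independent of $n$. On it, $\chi+u$ vanishes for some weight $\chi$ of $R_j$. Since $R_0$ is faithful, a general rational $(u_i)$ avoids this.

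Given a framing, set
$$F_{j,n}=\big[(Z\times\mathbb P(R_j^{\oplus n})\times\Phi)^{\rm ss}/G\big].$$
These are Deligne–Mumford stacks, smooth over $[Z/G]$ and proper over $Z/\!\!/G$.

**3.1.4. Theorem.** *The function $\mathrm P(\epsilon_a\varphi)$ has no pole at $\mathbb L^{1/2}=1$. The number $\chi(F_{j,n},\varphi)$ is a polynomial in $n$, of degree bounded independently of $\varphi$, and*
$$\int\epsilon_a\,\varphi\,d\chi=\frac1{\chi(\Phi)}\sum_jc_j\,\frac{d}{dn}\Big|_{n=0}\chi(F_{j,n},\varphi).\tag{2}$$
*The polynomiality and* (2) *also hold with $\chi^{\rm orb}$ on both sides.*

*Proof.* We apply Lemma 3.1.2. For $\lambda\in S$, decompose $\Phi$ into pieces $\Phi_c$ according to the position of the flags relative to the $\lambda$-weight filtrations. These pieces depend only on the face of $\lambda$. On each of them $\mu(-,\lambda)=\langle u_c,\lambda\rangle$, for a weight $u_c$ as in (F2).

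Over $\Phi_c$, the variety $Y_\lambda$ is $Z^{\lambda\ge0}\times\mathbb P(R_{j,c,\lambda}^{\oplus n})\times\Phi_c$. Here $R_{j,c,\lambda}\subset R_j$ is the sum of the weight spaces with $\langle\chi+u_c,\lambda\rangle\ge\eta$. The resulting fibre bundles over $\delta_\lambda$ are associated with filtered vector bundles, so $\mathrm P$ is multiplicative on them. Writing $[k]=(\mathbb L^k-1)/(\mathbb L-1)$, we obtain
$$\mathrm P(F_{j,n}\,\varphi)=\mathrm P(\delta_0\varphi)\,\mathrm P(\Phi)\,[n\dim R_j]-\int_{S/W}\mathrm P(\delta_\lambda\varphi)\sum_c\mathrm P(\Phi_c)\,[n\dim R_{j,c,\lambda}]\,d\chi_c .$$

Expand the right side as a Laurent series in $z=\log\mathbb L$. Its coefficients are polynomials in $n$. The polar coefficients vanish for all $n\ge0$, since $F_{j,n}$ is Deligne–Mumford, so they vanish identically. The constant term is $\chi(F_{j,n},\varphi)$. If $G\subset\mathrm{GL}_N$, each $\mathrm P(\delta_\lambda\varphi)$ has a pole of order at most $N$, so this polynomial has degree at most $N+1$.

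Differentiating at $n=0$ replaces $[nk]$ by $kz/(\mathbb L-1)$. By (F1), the sum $\sum_jc_j\dim R_{j,c,\lambda}$ is the sum of the $m_\theta$ with $\langle\theta+u_c,\lambda\rangle\ge\eta$. By (F2), deleting $u_c$ does not change the integral over any face. Since $\sum_c\mathrm P(\Phi_c)=\mathrm P(\Phi)$, we get
$$\sum_jc_j\frac d{dn}\Big|_{n=0}\mathrm P(F_{j,n}\,\varphi)=\frac z{\mathbb L-1}\,\mathrm P(\Phi)\,\mathrm P(\epsilon_a\varphi).$$
This proves the absence of poles and (2).

For the orbifold version, let $g$ be semisimple. Take the eigenspaces of $g$ in each $R_j$, with coefficient $c_j$, together with $\Phi^g$. A $g$-fixed point is $G$-semistable if and only if it is $G^g$-semistable, because an optimal destabilizing cocharacter can be chosen to commute with $g$. So these data form a framing of $(Z^g,G^g,a^g)$, and $\chi(\Phi^g)=\chi(\Phi)$.

Let $F^g_{j,n}$ be the disjoint union of the framed stacks for the eigenspaces of $R_j$. These stacks make up the inertia stack of $F_{j,n}$, so
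$$\chi(F_{j,n},\varphi)=\sum_{[g]}\chi^{\rm orb}(F_{j,n}^g,\varphi).\tag{3}$$
The classes that occur lie in a finite set independent of $n$, since all stabilizers already occur for $n=\dim R_j$.

Passing to $g$-fixed data either changes nothing, shrinks one of $Z,G,\Phi$, or splits some $R_j$. We may therefore use noetherian induction. If infinitely many $g$ change nothing, then all $F_{j,n}$ are empty and the orbifold integral is zero.

Otherwise, (3) gives polynomiality by induction. Let $D$ be the difference between the two sides of the orbifold version of (2), and $D^g$ the same difference for the fixed data. Equations (1)–(3) give $\sum_{[g]}D^g=0$. By induction, this sum is a positive multiple of $D$. ∎

**3.1.5. Corollary.** *The orbifold integral is unchanged when $Z$ is replaced by a closed invariant subscheme supporting $\varphi$. It vanishes if a non-trivial normal torus of $G$ acts trivially on $Z$.*

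*Proof.* The first statement follows from (2). By the same formula, replacing $G$ by its identity component multiplies the integral by $|\pi_0G|$. The torus then becomes central. ∎

### 3.2 Integration along the fibres

**3.2.1.** Let $\epsilon$ be an epsilon motive on $\mathcal X$. For a constructible function $\varphi$ on $\mathcal X$, define a function on $M$ by
$$(\pi^\epsilon\varphi)(x)=\int_{\pi^{-1}(x)}\epsilon\,\varphi\,d\chi^{\rm orb},$$
computed in any chart.

This is independent of the chart. By Corollary 3.1.5 and Luna's slice theorem, we may replace $Z$ by the fibre $G\times^HN$, where $H$ is the stabilizer of its closed point. The pair $(N,H)$ depends only on $\pi^{-1}(x)$. The stack $[Z^g/G^g]$ is the disjoint union of the $[N^h/H^h]$, over classes $h$ in $H$ conjugate to $g$. Thus (1) becomes a recursion over iterated fixed loci of $(N,H)$. By 2.2.2, its left sides depend only on $\epsilon$ and $\varphi$. It has at most one solution, as in Proposition 2.3.1.

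**3.2.2.** The derivative of a polynomial of bounded degree is a fixed linear combination of its values. So Theorem 3.1.4 gives, on each chart, a finite expression
$$\pi^\epsilon=\sum_kb_k\,(p_k)_*\,u_k^*,\qquad [Z/G]\xleftarrow{\ u_k\ }F_k\xrightarrow{\ p_k\ }Z/\!\!/G.\tag{4}$$
Here $F_k$ is Deligne–Mumford, $u_k$ is smooth, $p_k$ is proper, and $(p_k)_*$ integrates along the fibres using $\chi^{\rm orb}$. In particular, $\pi^\epsilon\varphi$ is constructible.

## 4 Lagrangian cycles

### 4.1 Non-conic cycles

**4.1.1.** Let $Z$ be closed in a smooth variety $U$. Write $\mathcal L(Z)$ for the group of algebraic Lagrangian cycles in $T^*U$ lying over $Z$. We do not require them to be conic.

If an irreducible Lagrangian dominates a subvariety $Z'$, its general fibre is a finite union of cosets of the conormal space of $Z'$. It is therefore equivalent to a closed multivalued $1$-form at the generic point of $Z'$. Consequently, $\mathcal L(Z)$ is independent of $U$ and satisfies smooth descent. We include a sign $(-1)^d$ in pullback along a smooth map of relative dimension $d$. This defines $\mathcal L(\mathcal X)$ for stacks.

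We identify constructible functions with conic cycles by
$$\mathrm{CC}(\mathrm{Eu}_{Z'})=(-1)^{\dim Z'}[T^*_{Z'}U],$$
where $\mathrm{Eu}$ is the local Euler obstruction. We use three standard facts [Sab, Ke].

- The map $\mathrm{CC}$ commutes with smooth pullback and proper pushforward.
- For projective $U$, the number $\chi(U,\varphi)$ is the intersection number of $\mathrm{CC}(\varphi)$ with the zero section.
- In a family over a pointed smooth curve, Verdier's specialization $\mathrm{sp}$ commutes with smooth pullback and proper pushforward, and $\mathrm{CC}(\mathrm{sp}\,\varphi)=\lim_{t\to0}\mathrm{CC}(\varphi_t)$.

A cycle $\Lambda$ can be translated by the differential of a regular function, and scaled by $c\in\mathbb C^\times$. Its limits $\Lambda_0$ and $\Lambda_\infty$, as $c\to0$ and $c\to\infty$, are conic Lagrangian cycles. Put
$$\partial\Lambda=\Lambda_\infty-\Lambda_0,$$
regarded as a constructible function.

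**4.1.2. Pushforward.** Let $p\colon U\to A$ be a proper map from a smooth Deligne–Mumford stack to a smooth variety. Define $p_*\Lambda$ by refined pullback and proper pushforward along
$$T^*U\longleftarrow U\times_AT^*A\longrightarrow T^*A .$$
The two symplectic forms have the same pullback to the middle term. So the resulting class, of dimension $\dim A$, has isotropic support, and is a well-defined Lagrangian cycle.

This operation is functorial. It commutes with étale base change, scaling, and translation by $dh$ for functions $h$ on $A$. It also commutes with limits. Indeed, refined pullback and proper pushforward commute with specialization of classes, and the supports are again isotropic.

On constructible functions, $p_*$ is the orbifold pushforward, and it commutes with $\mathrm{sp}$. Both statements reduce to the case of varieties, because constructible functions on $U$ are spanned by pushforwards of $1$ from smooth varieties proper over $U$.

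**4.1.3. Lemma.** *If $M$ is a proper algebraic space and $\Lambda\in\mathcal L(M)$, then $\chi(M,\partial\Lambda)=0$.*

*Proof.* If $M$ is smooth and projective, $\Lambda_0$ and $\Lambda_\infty$ are rationally equivalent in $T^*M$. They therefore have the same intersection number with the zero section.

In general, let $\Lambda$ be irreducible and dominate $Z'\subset M$. Pull its multivalued form back to a smooth projective birational model of $Z'$. The pushforward of the resulting cycle is $\Lambda$ plus cycles over smaller subvarieties. Since pushforward commutes with $\partial$, we conclude by induction on $\dim Z'$. ∎

### 4.2 Pushing forward to the good moduli space

**4.2.1. Proposition.** *For any epsilon motive, $\pi^\epsilon$ commutes with specialization. It extends to a map $\mathcal L(\mathcal X)\to\mathcal L(M)$ commuting with $\partial$.*

*Proof.* The first statement follows from (4). By (F3), each $F_k$ is closed in a smooth Deligne–Mumford stack that is proper over $V/\!\!/G$, hence over an affine space. So (4) defines an extension to Lagrangian cycles on each chart. It remains to show that these extensions agree.

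Let $Q$ be the difference of two of them, over an affine scheme $M'$ étale over both charts. Then $Q$ vanishes on conic cycles. It commutes with $\Lambda\mapsto\Lambda_\infty$, and with translation by $dh$ for $h\in\mathcal O(M')$.

Suppose that $Q\Lambda\neq0$. Embed $M'$ in an affine space, and choose a point lying on exactly one component of $Q\Lambda$. After translating by the differential of a linear function, we may assume that this point lies on the zero section. Near its base point, $(Q\Lambda)_\infty$ is a non-zero multiple of the normal cone of the zero-section intersection in that component. This contradicts $(Q\Lambda)_\infty=Q(\Lambda_\infty)=0$. ∎

## 5 Deformation invariance

### 5.1 The Behrend function in a family

**5.1.1. Condition (Fam).** Let $B$ be a connected scheme of finite type. Let $\mathfrak X\to B$ be a derived Artin stack, locally of finite presentation, with a relative $(-1)$-shifted symplectic structure [PTVV]. Let $\mathcal X$ be its classical truncation, or a $\mathbb G_m$-rigidification of the truncation. We assume that $\mathcal X$ has a good moduli space $M$ proper over $B$.

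The symplectic form need not be exact, and $\mathcal X$ need not be flat over $B$.

**5.1.2. Proposition.** *Assume* (Fam), *with $B$ a smooth curve and $0\in B$. Let $\nu$ be a constructible function restricting to $\nu_{\mathcal X_b}$ for general $b$, such as $-\nu_{\mathcal X}$. Then there is $\Lambda\in\mathcal L(\mathcal X_0)$ with*
$$\mathrm{sp}\,\nu-\nu_{\mathcal X_0}=\partial\Lambda .$$

*Proof.* Rigidification preserves $\mathcal L$ and changes Behrend functions by a sign, so we may ignore it. Fix a uniformizer $t$ at $0$.

*Step 1. Local equations.* Let $Z\to\mathcal X$ be smooth, with $Z$ affine. Embed $Z$, with ideal $I$, in an affine scheme $U$ smooth over $B$. All forms below are relative to $B$.

There is a natural filtered map from the Hodge-completed derived de Rham complex of $Z/B$ to the $I$-adically completed de Rham complex of $U/B$ [Bh, §§4–5]. It sends $F^2$ to the subcomplex
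$$\hat I^2\to\hat I\,\hat\Omega^1\to\hat\Omega^2\to\cdots .$$
The symplectic form pulls back to a class in $H^1(F^2)$. It therefore determines a closed form in $\hat I\hat\Omega^1$ modulo $d(\hat I^2)$, functorially in $(Z,U)$.

Call $\alpha\in I\,\Omega^1$ *admissible* if it agrees modulo $I^3$ with a representative of this class, and its zero scheme is $Z$. An admissible form satisfies
$$d\alpha\in I^2\,\Omega^2.\tag{5}$$

Admissible forms exist near any point $z$ at which the embedding is minimal. Indeed, contraction with $\alpha$ is the composite
$$T_z(Z/B)\to H^0(\mathbb T_{\mathfrak X/B}|_z)\simeq H^{-1}(\mathbb L_{\mathfrak X/B}|_z)\to H^{-1}(\mathbb L_{Z/B}|_z)=I/\mathfrak m_zI .$$
The first and last maps are surjective, because $Z$ is smooth over the truncation. By Nakayama's lemma, the coefficients of $\alpha$ generate $I$ near $z$.

*Step 2. Limit cycles.* Let $\Gamma_t\subset T^*U_t$ be the graph of an admissible form. For rational $q>0$, put
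$$\Lambda^q=\lim_{t\to0}t^{-q}\,\Gamma_t .$$
After a base change making $s=t^q$ a function on $B$, this is the special fibre of $Y=\operatorname{Spec}\mathcal O_U[I/s]$, embedded in $T^*(U/B)$ by $\alpha/s$. Since $I\mathcal O_Y\subset(s)$, it lies over $Z_0$.

After a further base change, the normalization of $Y$ is smooth over $B$ at the generic points of its special fibre. The symplectic form pulls back to $d\alpha/s$, which is divisible by $s$ by (5). Thus $\Lambda^q$ is Lagrangian.

Apply the same argument to a constant family. It shows that $\lim_{c\to\infty}c\,\Gamma_t$, which is the normal cone of $Z_t$ in $U_t$, is Lagrangian. As in [Be], this cone equals $\mathrm{CC}(\nu_{Z_t})$, by the definition of $\nu$.

*Step 3. Varying $q$.* Trivialize $\Omega^1$, and embed $U$ in $\mathbb A^m\times B$. Take the closure of $\Gamma_t$ in a product of two projective spaces, compactifying the base and the fibres. Write its Chow form as $\sum_k\gamma_k(t)$, where $\gamma_k$ has weight $k$ for scaling the fibres.

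The Chow form of $\lim t^{-q}\overline\Gamma_t$ is the sum of the leading coefficients of those $\gamma_k$ for which $\operatorname{ord}_t\gamma_k-qk$ is least. So, outside a finite set of values of $q$, the cycle $\Lambda^q$ is conic and locally constant in $q$. Just below an exceptional value $q$ it equals $(\Lambda^q)_0$, and just above it equals $(\Lambda^q)_\infty$.

For small $q$ it is $\lim_{c\to\infty}c\,\Gamma_0$, and for large $q$ it is $\lim_{t\to0}\lim_{c\to\infty}c\,\Gamma_t$. Components at infinity stay at infinity throughout. Hence
$$\lim_{t\to0}\mathrm{CC}(\nu_{Z_t})-\mathrm{CC}(\nu_{Z_0})=\sum_q\partial\Lambda^q,\tag{6}$$
with finitely many non-zero terms.

*Step 4. Gluing.* Two admissible forms on $U$ differ by an element of $I\,dI+I^2\Omega^1$. They define two embeddings of the same scheme $Y$. On $Y_0$, these embeddings differ by vectors conormal to $Z_0$. Both images are Lagrangian, so they agree by the description in 4.1.1.

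Replacing $(U,\alpha)$ by $(U\times\mathbb A^k,\alpha+\sum x_i\,dx_i)$ replaces $Y$ by $Y\times\mathbb A^k$. This does not change $\Lambda^q\in\mathcal L(Z_0)$. Given two embeddings $U_1$ and $U_2$, the embedding in $U_1\times_BU_2$ is étale locally of this form over each factor. So $\Lambda^q$ is independent of all choices.

The construction commutes with smooth base change on $U$. Hence the cycles $(-1)^{\dim(Z/\mathcal X)}\Lambda^q$ descend to $\mathcal X_0$. Sum them over the finitely many $q$ that are exceptional on a finite atlas, and apply (6). ∎

### 5.2 Numerical invariants

For an epsilon motive $\epsilon$ on $\mathcal X$, define
$$\mathrm{DT}^{\rm orb}(\mathcal X_b,\epsilon)=\int_{\mathcal X_b}\epsilon\,\nu_{\mathcal X_b}\,d\chi^{\rm orb}:=\chi(M_b,\pi^\epsilon\nu_{\mathcal X_b}).$$
If $\mathcal X_b$ is Deligne–Mumford and $\epsilon=1$, this is Behrend's number $\chi^{\rm orb}(\mathcal X_b,\nu)$.

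**5.2.1. Theorem.** *Assume* (Fam). *For every epsilon motive $\epsilon$, the number $\mathrm{DT}^{\rm orb}(\mathcal X_b,\epsilon)$ is independent of $b\in B(\mathbb C)$.*

*Proof.* The hypotheses are stable under base change, so we may assume that $B$ is a smooth connected curve. Fix any $0\in B$, and take $\nu$ and $\Lambda$ as in Proposition 5.1.2. Since $M\to B$ is proper, the invariant of a general fibre is $\chi(M_0,\mathrm{sp}\,\pi^\epsilon\nu)$. By Proposition 4.2.1, this equals
$$\chi(M_0,\pi^\epsilon\,\mathrm{sp}\,\nu)=\chi(M_0,\pi^\epsilon\nu_{\mathcal X_0})+\chi(M_0,\partial\,\pi^\epsilon\Lambda).$$
The last term vanishes by Lemma 4.1.3. ∎

### 5.3 Cohomological invariants

**5.3.1.** Now let $\mathcal X$ be the truncation of $\mathfrak X$, with a square root $K^{1/2}$ of $\det\mathbb L_{\mathfrak X/B}|_{\mathcal X}$. Each fibre carries the DT Hodge module $\mathcal P_b$ of [BBBJ].

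For $x\in M_b$, take the weight polynomial of compactly supported cohomology of $\epsilon|_{\pi^{-1}(x)}$ with coefficients in $\mathcal P_b$, and evaluate it at $\mathbb L^{1/2}=1$. Let $\mathrm{DT}^{\rm coh}(\mathcal X_b,\epsilon)$ be the Euler integral of this function over $M_b$. In the Deligne–Mumford case with $\epsilon=1$, it is the Euler characteristic of $H^*(\mathcal X_b,\mathcal P_b)$.

**5.3.2. Theorem.** *Under* (Fam), *the number $\mathrm{DT}^{\rm coh}(\mathcal X_b,\epsilon)$ is well defined and independent of $b$.*

*Proof.* The proof of (2) applies with $\mathcal P_b$ in place of $\varphi$. Formula (3) holds with $\operatorname{tr}(g\mid\mathcal P_b)$ as the function on $F^g_{j,n}$. So, on a chart, the value at $x$ is
$$\sum_{[g]}\int\epsilon_{a^g}\,\operatorname{tr}(g\mid\mathcal P_b)\,1_{\pi^{-1}(x)}\,d\chi^{\rm orb}.$$
Only elements with $g^N=1$ contribute, for some fixed $N$.

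The stacks $[Z^g/G^g]$ with $g^N=1$ are charts for $\mathcal Y=\mathrm{Map}(\mathrm B\mu_N,\mathcal X)$, and the $\epsilon_{a^g}$ define an epsilon motive on it. Its derived enhancement is relatively symplectic, since its tangent complex is the invariant part of that of $\mathfrak X$. Its good moduli space is finite over $M$ by [Bu3, Theorem 3.1]. By Theorem 5.2.1, it suffices to show that
$$\operatorname{tr}(g\mid\mathcal P_b)=\kappa\,\nu_{\mathcal Y_b}$$
for a locally constant function $\kappa$ on $\mathcal Y$.

For a representation $E$ of $\langle g\rangle$, put $s(E)=(-1)^{\dim E/E^g}\det(g\mid E)$. This is multiplicative in $E$, and equals $1$ on orthogonal representations.

Near a fixed point $z$, write $Z_b$ as the critical locus of an invariant function on a smooth variety $U'$, minimal at $z$. Then $\mathcal P_b$ is the vanishing cycle sheaf, twisted by the torsor of compatible isomorphisms $K^{1/2}\otimes\det\mathfrak g^*\simeq K_{U'}$. The Lefschetz formula on the Milnor fibre gives the required identity with
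$$\kappa=s(T_zZ_b)\,s(\mathfrak g)^{-1}\operatorname{tr}(g\mid K^{1/2}_z).$$

Finally, choose an equivariant embedding $Z\subset U$ over $B$, minimal at $z$, and an invariant admissible form $\alpha$. At each nearby fixed point $z'$, the derivative of $\alpha$ is a symmetric form on $T_{z'}(U/B)$ with kernel $T_{z'}(Z/B)$. Hence $s(T_{z'}(Z/B))=s(T_{z'}(U/B))$, which is locally constant. ∎

## 6 Complexes on Calabi–Yau threefolds

### 6.1 Invariants

**6.1.1. The setting.** Let $X\to B$ be a smooth projective family of threefolds with trivial canonical bundles, with $B$ a smooth connected quasi-projective variety. Let $\tau$ be either a stability condition over $B$ in the sense of [BLM+], or slope stability for one-dimensional sheaves.

The stack $\mathcal M$ of semistable objects of a fixed class and phase has a good moduli space proper over $B$. This is [BLM+, Theorem 21.24] in the first case, and Simpson's construction in the second. Locally on $B$, it is the truncation of a relatively $(-1)$-shifted symplectic stack [PTVV].

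Let $L$ be a shifted line bundle on $X$, and choose a sign for the biduality of $\mathbb D=\mathbb R\mathcal Hom(-,L)$. If $\tau$ is self-dual, we have the stack $\mathcal M^{\rm sd}=\mathcal M^{\mathbb Z_2}$ of semistable self-dual objects.

**6.1.2. Theorem.** *In this setting:*

(i) *The generalized DT invariant $-\int_{\mathcal M_b}(\mathbb L-1)\,\epsilon\,\nu\,d\chi$ of* [JS, PT] *is independent of $b$.*

(ii) *If $\tau$ is self-dual, then $\int_{\mathcal M^{\rm sd}_b}\epsilon^{\rm sd}\,\nu\,d\chi^{\rm orb}$ is independent of $b$.*

*Proof.* For (i), the invariant is $\int\epsilon\,\nu\,d\chi$ on the rigidified stack. At a polystable object $E$, let $g\neq1$ be a semisimple element of $G=\mathrm{Aut}(E)/\mathbb G_m$. A lift of $g$ has at least two eigenspaces on $E$. Scaling them gives a non-trivial normal torus of $G^g$, which acts trivially on $\mathrm{Ext}^1(E,E)^g$. By Corollary 3.1.5, only $g=1$ contributes to (1). So the invariant equals $\mathrm{DT}^{\rm orb}$, and Theorem 5.2.1 applies.

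For (ii), the good moduli space of $\mathcal M^{\rm sd}$ is finite over that of $\mathcal M$ [Bu3, Theorem 3.1]. The tangent complex of the derived fixed locus is the invariant part of $\mathbb R\mathrm{Hom}(E,E)[1]$. The Serre pairing is invariant, so it restricts non-degenerately to this part. Thus (Fam) holds locally on $B$, and Theorem 5.2.1 applies by 2.2.4(i). ∎

**6.1.3. Proposition.** *Every such family has a stability condition over $B$ that is self-dual for $L=\mathcal O_X$.*

*Proof.* We use Li's construction [Li], extended to families in [LLL+]. Choose an embedding $\iota\colon X\hookrightarrow\mathbb P^n_B$ and an elliptic curve $C$. Let $h\colon C^n\to\mathbb P^n$ be the quotient by signed permutations, and put $H=c_1(h^*\mathcal O(1))$.

For $\operatorname{Im}\zeta>0$, there is a stability condition $\tau_\zeta$ on $C^n$ with central charge $Z=-\int e^{-\zeta H}\operatorname{ch}$. For $\operatorname{Im}\zeta\gg0$, it induces a stability condition over $B$. An object $E$ is semistable of a given phase exactly when $h^*\iota_*E$ is.

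By Grothendieck duality, $h^*\iota_*$ intertwines $\mathbb D$ on each fibre with
$$\mathbb D'=\mathbb R\mathcal Hom(-,h^*\omega_{\mathbb P^n})[n-3].$$
Take $\operatorname{Re}\zeta=-(n+1)/2$. Then $Z(\mathbb D'F)=-\overline{Z(F)}$. Numerical stability conditions on $C^n$ are determined by their central charge and the phase of points [LMP+]. So the dual of $\tau_\zeta$ is a shift $\tau_\zeta[k]$. Rotating all phases by half of this shift makes it self-dual, and the induced condition is then self-dual too. ∎

**6.1.4. Remark.** For self-dual objects, only involutions contribute to (1), since any eigenvalue other than $\pm1$ produces a central torus acting trivially on the fixed locus. So (1) is a sum over orthogonal decompositions $E=E_+\oplus E_-$. Taking $\varphi=1$, the generating series of the numbers $\int\epsilon^{\rm sd}d\chi^{\rm orb}$ is the square root of that of the invariants ${}^\chi\mathrm J^{\rm sd}$ of [Bu1].

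### 6.2 A counterexample

The mechanism is the potential $v^4-tv^2$ on $[\mathbb A^1/\mathbb Z_2]$. Its orbifold count is $3/2$ for all $t$. Its count without orbifold weights is $3$ for $t=0$, and $2$ otherwise.

**6.2.1. Theorem.** *There is a smooth projective family of Calabi–Yau threefolds with $H^1(\mathcal O)=0$ in which the invariants $\mathrm{DT}^{\rm sd}_\theta(\tau^{\rm P}_{L,\omega})$ of* [Bu1, §7.4] *are not constant.*

*Proof.* Let $Q=\{xy=z_1z_2z_3\}\subset\mathbb A^5$, and let $\tilde Q\to Q$ be the blow-up of the ideals $(x,z_1)$ and $(y,z_3)$. This is a small resolution. Over the punctured $z_3$-, $z_1$- and $z_2$-axes, its fibres are copies of $\mathbb P^1$. Their degrees for the two tautological line bundles are $(1,0)$, $(0,1)$ and $(1,1)$, respectively. The fibre over the origin is a chain $C_1\cup C_2$ of degrees $(1,0)$ and $(0,1)$.

Substitute for $x,y,z_1,z_2,z_3$ forms on $\mathbb P^4$ of degrees $1,4,1,1,3$, general among those vanishing at a fixed point $p$. Replace $z_3$ by $z_3+tw$ for a general cubic $w$. Let $X_t$ be the resulting pullback of $\tilde Q$.

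The threefold $X_0$ is smooth away from the fibre over $p$, by Bertini's theorem. Near that fibre, it is a hypersurface in $\tilde Q$ whose equation has general linear part. The differential of $\tilde Q\to\mathbb A^5$ has rank at least two along the curve $C_1\cup C_2$, so this hypersurface is smooth. For $t$ near $0$, then, $X_t$ is a small resolution of a quintic. It is a Calabi–Yau threefold with $H^1(\mathcal O)=0$.

For small $t\ne0$, the exceptional locus consists of disjoint $(-1,-1)$-curves. By Bézout's theorem, there are $4$, $12$ and $12$ of degrees $(1,0)$, $(0,1)$ and $(1,1)$. At $t=0$, one curve of each kind is replaced by the chain $C_1\cup C_2$.

Take $L=\mathcal O_X[2]$. In a class $(0,0,\beta,0)$, the $\tau^{\rm P}_{L,\omega}$-semistable objects are the slope semistable one-dimensional sheaves with $\chi=0$. Choose the sign for which the sheaves $\mathcal O_{\mathbb P^1}(-1)$ are self-dual. We sum the invariants over the finitely many contracted classes $\beta$ of degree $(1,1)$. These sheaves have no isotropic subobjects of slope zero, so $\epsilon^{\rm sd}=\delta^{\rm sd}$.

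For $t\neq0$, there are two kinds of self-dual sheaves:

- $12$ sheaves $\mathcal O_C(-1)$, with automorphism group $\mathbb Z_2$;
- $48$ sums $\mathcal O_C(-1)\oplus\mathcal O_{C'}(-1)$, with automorphism group $\mathbb Z_2^2$.

All of them are rigid. The stack $\mathrm B\mathbb Z_2$ has motive $1$, so the total of $\mathrm{DT}^{\rm sd}$ is $60$. The orbifold total is $12/2+48/4=18$.

For $t=0$, a semistable sheaf on $C_1\cup C_2$ in this class is an extension between $\mathcal O_{C_1}(-1)$ and $\mathcal O_{C_2}(-1)$. Duality reverses the order of the extension, so only the split one is self-dual. There are therefore $11$ rigid simple sheaves and $48$ sums.

Let $\Sigma$ be the sum of the Behrend function over these $48$ points. Theorem 6.1.2(ii) gives $11/2+\Sigma/4=18$, so $\Sigma=50$. The total of $\mathrm{DT}^{\rm sd}$ at $t=0$ is $11+50=61$. Since $61\neq60$, the invariant of at least one class is not constant. ∎

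## Appendix A. Proof of the spanning lemma

We prove Lemma 2.1.2. A function invariant along a line $\ell$ is a combination of indicator functions of closed convex cones containing $\ell$. Its transform is therefore supported on $\ell^\perp$. This proves one direction.

For the converse, suppose that $f^\vee$ vanishes at all generic points. By linear algebra, it suffices to show that every primitive functional kills $f$. Write $f=\sum c_C1_C$, where $C$ runs over closures of faces. The transform $f\mapsto f^\vee$ is injective, because polarity is an involution on closed convex cones.

Suppose that $f\ne0$. Let $E\subset\mathfrak t^*$ be a subspace of maximal dimension such that $f^\vee$ is non-zero on a non-empty open subset of $E$. Then $E\neq\mathfrak t^*$.

For general $\theta\in E$ and small $\zeta\in\mathfrak t^*$, we have $f^\vee(\theta+\zeta)=f^\vee(\theta)\,1_E(\zeta)$. We also have
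$$f^\vee(\theta+\zeta)=f_\theta^\vee(\zeta),\qquad f_\theta=\sum_{C:\ \theta|_C\le0}c_C\,1_{C\cap\theta^\perp}.$$
Injectivity gives $f_\theta=f^\vee(\theta)\,1_{E^\perp}$. Taking $\theta$ with $f^\vee(\theta)\neq0$ shows that $E^\perp$ is a union of faces, hence a non-zero flat.

Choose a face $\sigma$ open in $E^\perp$, and put
$$f'=\sum_{C\supset\sigma}c_C\,1_{C+E^\perp}.$$
This function is constant on the faces of the subarrangement of hyperplanes containing $E^\perp$, so primitive functionals kill it. Its transform is supported on $E$. At a general $\theta\in E$, that transform equals $f_\theta|_\sigma=f^\vee(\theta)$.

Replacing $f$ by $f-f'$ removes $E$ from the finite list of such subspaces of maximal dimension, and adds no others of that dimension. Repeating this reduces $f$ to zero. ∎

## Appendix B. Proof of the inversion formula

We prove Lemma 3.1.2. The identity is clear over $Y^{\rm ss}$.

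The unstable locus has the Kempf–Hesselink stratification into pieces $G\times^{P_\beta}S_\beta$, where $\beta\in S$ is an optimal destabilizing direction [Ki]. The function $\mu(-,\beta)$ takes finitely many positive values on the sets $S_\beta$, determined by the weights. Choose $\eta$ below all of them, so that $S_\beta\subset Y_\beta$. We must show that the integral restricts to $[S_\beta/P_\beta]$ on each stratum.

By the Bruhat decomposition $P_\beta\backslash G/P_\lambda=W_\beta\backslash W/W_\lambda$, this restriction is
$$\int_{\lambda\in S}\frac{|W_\beta\cap W_\lambda|}{|W_\beta|}\,\big[(S_\beta\cap Y_\lambda)/(P_\beta\cap P_\lambda)\big]\,d\chi_c .$$

Fix $(z,x)\in S_\beta$. The conditions $z\in Z^{\lambda\ge0}$ and $\mu(x,\lambda)\ge\eta|\lambda|$ define a closed convex cone containing $\beta$ but not $-\beta$. Similarly, for $g\in P_\beta$, the condition $g\in P_\lambda$ defines a closed convex cone containing $\beta$.

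Along a half great circle from $\beta$ to $-\beta$, each of these conditions therefore holds on a closed initial segment. The integrand takes finitely many values. On the open half circle it is thus supported on finitely many half-open intervals $(\lambda',\lambda'']$, and is constant on each. Such intervals have $\chi_c=0$.

By Fubini's theorem for $\chi_c$, the integral over $S\setminus\{\pm\beta\}$ vanishes. The point $-\beta$ contributes zero, and $\beta$ contributes $[S_\beta/P_\beta]$. ∎
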